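\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\pf}{\noindent{\bf Proof.\hspace{2mm}}}
\newcommand{\ef}{\hfill$\Box$\vskip 3mm}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\bR}{\mathbb R}
\newcommand{\gm}{\mathfrak m}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Kramers-Fokker-Planck operator and Witten Laplacian]{Equivalence of global heat kernel estimates for the Kramers-Fokker-Planck operator and the Witten Laplacian}
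\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q84, 35K08, 35H10, 58J35, 60J60}
\keywords{Global-in-time estimates, Kramers-Fokker-Planck operator, Witten Laplacian, hypoelliptic Laplacian, anomalous diffusion}

\begin{abstract}
We consider the Kramers-Fokker-Planck equation with an arbitrary potential of bounded gradient, on $\bR^n$ or on a manifold of bounded geometry. We prove that its fundamental solution satisfies two-sided Gaussian bounds for large times if and only if the Gibbs measure is doubling and satisfies the Poincar\'e inequality. More generally, for any space-time scaling, including the subdiffusive ones, two-sided bounds hold for this operator if and only if they hold for the Witten Laplacian, and all $L^p-L^q$ norms of the two semigroups are then comparable. With no condition at infinity, the two heat kernels have the same uniform decay rates and the two equations are simultaneously recurrent or transient.
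\end{abstract}

\maketitle

\section{Introduction}

A particle which moves in a force field $-\na V$ and exchanges energy with a heat bath is described, since Kramers \cite{kr}, by a kinetic equation in position and velocity. When mass, temperature and friction are equal to one, this Kramers-Fokker-Planck (KFP) equation reads $\p_tu+Pu=0$, with
\begin{equation}\label{P}
P=-\Delta_v+\frac14|v|^2-\frac n2+A,\qquad A=v\cdot\na_x-\na V(x)\cdot\na_v .
\end{equation}
We let $x$ vary in a connected, complete, non-compact Riemannian manifold $M$ of dimension $n\ge1$. Then $z=(x,v)\in TM$ and $v\cdot\na_x$ is the generator of the geodesic flow. The reader may keep in mind $M=\bR^n$. Our standing assumptions are local ones: $M$ has bounded geometry (positive injectivity radius, bounded curvature tensor and covariant derivatives), and $V$ is a smooth real function with
\begin{equation}\label{ass}
\|\na V\|_\infty<\infty .
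\end{equation}
No constant below depends on higher derivatives of $V$. The potential may be unbounded from above and from below.

Let $\gm=(2\pi)^{-n/4}e^{-|v|^2/4-V/2}$, so that $P\gm=0$, and introduce the Gibbs measures $\mu=\gm^2dxdv$ on $TM$ and $\nu=e^{-V}dx$ on $M$. One has
\[
e^{-tP}=\gm\,S_t\,\gm^{-1},\qquad S_t=e^{-t(A+N)},\qquad N=-\Delta_v+v\cdot\na_v .
\]
We denote by $p_t(z,z')$ the kernel of the Markov semigroup $S_t$ with respect to $\mu$. The elliptic counterpart of $P$ is the Witten Laplacian
\[
\Delta_V=-\Delta+\frac14|\na V|^2-\frac12\Delta V=e^{-V/2}Le^{V/2},\qquad L=-\Delta+\na V\cdot\na ,
\]
and $h_t(x,x')$ is the kernel of $e^{-tL}$ with respect to $\nu$.

A guiding principle of the subject is that the large-time behavior of $e^{-tP}$ can be read from $\Delta_V$. For confining potentials, see \cite{hrn,hln}. In the absence of confinement it has been verified for particular classes of potentials on $\bR^n$. For quickly decaying $V$, asymptotics in weighted $L^2$ spaces are obtained from the resolvent in \cite{w3} ($n=3$), \cite{nw} ($n=1$) and \cite{pwz} ($n\ge4$). From \cite{w3}, Wang and Zhu \cite{wz} deduce that the $L^p-L^q$ norms of $e^{-tP}$ decay like those of the heat semigroup if $n=3$ and $V$ is short-range. Their theorem is the starting point of this paper. Hypocoercivity gives $L^2$ decay rates for $V=0$ and for logarithmic potentials (\cite{bdmms,bds,bdz}). Recently Gaddy proved an upper bound of Nash-Aronson type for bounded potentials \cite{g1} and large-scale regularity for periodic ones \cite{g2}. On manifolds, $P$ is the scalar part of Bismut's hypoelliptic Laplacian, whose heat kernel is studied on compact manifolds in \cite{bl} and on symmetric spaces in \cite{bis}.

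For $h_t$ the theory is much more complete, since the geometries which produce a given behavior are characterized. By the theorem of Grigor'yan \cite{gr1} and Saloff-Coste \cite{sc1}, two-sided Gaussian bounds are equivalent to volume doubling and the Poincar\'e inequality. Barlow and Bass \cite{bb} found the corresponding result for anomalous diffusion (see also \cite{bbk,ghl}). Uniform decay rates are equivalent to Nash inequalities (\cite{var,cou}). We prove that these characterizations hold for the KFP equation, with the same geometric conditions.

Let $d$ be the distance of $M$ and $\nu(x,r)=\nu(B(x,r))$. The time needed to travel a distance $r$ is measured by a continuous increasing function $\Psi$ such that $\Psi(r)=r^2$ for $r\le1$ and, for some $C\ge1$ and $\beta\ge2$,
\begin{equation}\label{Psi}
C^{-1}(R/r)^2\le\Psi(R)/\Psi(r)\le C(R/r)^\beta,\qquad 0<r\le R .
\end{equation}
Put $r_t=\Psi^{-1}(t)$ and
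\[
\Phi(d,t)=\sup_{r>0}\Big(\frac dr-\frac t{\Psi(r)}\Big),\qquad
G^c_t(x,x')=\frac{\exp\big(-c\,\Phi(d(x,x'),t)\big)}{\nu(x,r_t)} .
\]
If $\Psi(r)=r^2$, then $\Phi=d^2/4t$. If $\Psi(r)=r^\beta$ for $r\ge1$, then $\Phi\asymp(d^\beta/t)^{1/(\beta-1)}$ for $d\le t$. Here $\asymp$ means that the ratio is bounded from above and from below by positive constants. Our main result is

\begin{theorem}\label{th1}
Under the standing assumptions, the following are equivalent.

(a). There is $C>0$ such that $C^{-1}G^C_t\le h_t\le CG_t^{1/C}$ on $M\times M$ for all $t>0$.

(b). There is $C>0$ such that
\begin{align}
p_t(z,z')&\le Ce^{(|v|^2+|v'|^2)/8}\,G^{1/C}_t(x,x')&&\text{for } t\ge C,\ z,z'\in TM,\label{U}\\
p_t(z,z')&\ge C^{-1}G^{C}_t(x,x')&&\text{for } t\ge C(1+d(x,x')),\ |v|,|v'|\le1 .\label{Lo}
\end{align}
When $\Psi(r)=r^2$, they are also equivalent to

(c). There is $C>0$ such that for every ball $B=B(x,r)$ and every smooth $g$, with $\nu$-mean $g_B$ on $B$,
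\[
\nu(x,2r)\le C\nu(x,r),\qquad \int_B|g-g_B|^2d\nu\le Cr^2\int_B|\na g|^2d\nu .
\]
\end{theorem}

The bound $1$ on the velocities in \eqref{Lo} can be replaced by any fixed number, with the same proof. As in \cite{wz}, we write $\|\cdot\|_{p\to q}$ for operator norms between the unweighted Lebesgue spaces.

\begin{cor}\label{cor}
If the conditions of Theorem \ref{th1} hold, there are $C,K>0$ such that for $t\ge C$ and $1\le p\le q\le\infty$,
\begin{equation}\label{pq}
C^{-1}\|e^{-t\Delta_V/K}\|_{p\to q}\le\|e^{-tP}\|_{p\to q}\le C\|e^{-Kt\Delta_V}\|_{p\to q},
\end{equation}
and
\begin{equation}\label{1inf}
\|e^{-tP}\|_{1\to\infty}\asymp\sup_{x\in M}\frac{e^{-V(x)}}{\nu(x,r_t)} .
\end{equation}
\end{cor}

The second theorem requires neither doubling nor any other condition at infinity. We call \emph{rate} a concave $C^1$ function $\Lambda$ on $[0,\infty[$ such that $\Lambda'>0$ and $\inf_t\Lambda'(2t)/\Lambda'(t)>0$. Examples are $\log\log(e+t)$, $\alpha\log(1+t)$ with $\alpha>0$, and $(1+t)^\alpha$ with $0<\alpha\le1$. Functions on $M$ are regarded as functions on $TM$, and $\w{\cdot,\cdot}$, $\|\cdot\|$ refer to $L^2(\mu)$.

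\begin{theorem}\label{th2}
Under the standing assumptions, one has:

(a). Let $\Lambda$ be a rate. If one of the two quantities
\[
\sup_{x,x'}h_t(x,x'),\qquad \sup_{z,z'}e^{-(|v|^2+|v'|^2)/8}p_t(z,z')
\]
is $O(e^{-\Lambda(ct)})$ as $t\to\infty$ for some $c>0$, then so is the other, for some $c>0$.

(b). There is $C>0$ such that for real $g\in C_0^\infty(M)$ and $0<\la\le1$,
\[
\w{g,(\la+L)^{-1}g}\le\w{g,(\la+A+N)^{-1}g}\le C\big(\w{g,(\la+L)^{-1}g}+\|g\|^2\big).
\]
In particular $S_t$ is transient, in the sense that $\int_0^\infty\w{g,S_tg}dt<\infty$ for all $0\le g\in C_0^\infty(M)$, if and only if $e^{-tL}$ is.
\end{theorem}

Thus the decay found in \cite{wz} is governed by the volume growth of $\nu$ rather than by the decay of the force. Applications are given in Section 5. They include bounds of Li-Yau type for the hypoelliptic Laplacian in non-negative Ricci curvature, uniform in the high-friction limit, and bounded forces on $\bR^n$ under which the particle travels a distance $t^{1/\beta}$, for any prescribed $\beta>2$.

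The classical proofs for $h_t$ go through a scale-invariant parabolic Harnack inequality. For the KFP equation this inequality is false at large scales, even if $V=0$ (Remark \ref{harnack}). We work instead with the fundamental solution itself. The upper bound comes from a recursion over dyadic scales for exponentially weighted $L^2$ norms, which gives the on-diagonal and the off-diagonal decay together. Such weights go back to Davies \cite{dav} and Grigor'yan \cite{gr2}; see \cite{ms} for the anomalous case. The lower bound starts from the logarithmic estimate of Nash \cite{nash,fs}. Here it controls only derivatives in $v$, and passing to derivatives in $x$ produces an error of critical size, which we remove by averaging over time windows of a suitable length. The converse adapts an idea of Kusuoka and Stroock \cite{ks}.

Let $J(x,v)=(x,-v)$. The adjoint of $A+N$ in $L^2(\mu)$ is $-A+N$, and by \eqref{ass} neither of the associated diffusions explodes. Hence $p_t$, which is smooth by H\"ormander's theorem, has integral one in each variable, and
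\begin{equation}\label{J}
p_t(z,z')=p_t(Jz',Jz).
\end{equation}
Every estimate on $p_t(\cdot,z)$ therefore has a counterpart for $p_t(z,\cdot)$.

Section 2 contains the estimates at unit scale. Theorem \ref{th2} is proved in Section 3, and Theorem \ref{th1} and its corollary in Section 4.

\section{Local estimates for the KFP equation}

Only the standing assumptions are used in this section. For $\Omega\subset M$, we write $\int_\Omega f\,d\mu$ for the integral over $\{x\in\Omega\}$, and $\fint$ denotes an average. Let $\Pi$ be the Gaussian average in $v$. We shall use the identity $\Pi(vf)=\Pi(\na_vf)$ and the Gaussian Poincar\'e inequality $\Pi|f-\Pi f|^2\le\Pi|\na_vf|^2$. Consider smooth solutions of
\begin{equation}\label{eq}
(\p_t+A+N)f=F .
\end{equation}

\begin{lemma}\label{energy}
Let $\eta$ be a bounded Lipschitz function on $M$. Assume that $f$ and $F$ are real, and that their $L^2(\mu)$ norms over the support of $\eta$ are locally bounded in $t$. Then
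\begin{equation}\label{en0}
\frac12\frac d{dt}\|\eta f\|^2+\|\eta\na_vf\|^2=2\w{f\na\eta,\eta\na_vf}+\w{\eta F,\eta f},
\end{equation}
and consequently
\begin{equation}\label{en}
\frac d{dt}\|\eta f\|^2+\|\eta\na_vf\|^2\le4\|f\na\eta\|^2+2\w{\eta F,\eta f}.
\end{equation}
If in addition $F=0$, $f\ge0$ and $\eta\in H^1(\nu)$, then $w=\log(1+f)$ solves \eqref{eq} with right-hand side $|\na_vw|^2$, and
\begin{equation}\label{log}
\frac d{dt}\int\eta^2w\,d\mu=\|\eta\na_vw\|^2+2\w{\na\eta,\eta\na_vw}.
\end{equation}
\end{lemma}

\pf The vector field $A$ preserves $\mu$, and $N=\na_v^*\na_v$. For $\phi=f^2/2$ or $\phi=w$, one has formally
\[
-\int\eta^2A\phi\,d\mu=\int\phi\;v\cdot\na(\eta^2)\,d\mu=\int\na(\eta^2)\cdot\na_v\phi\,d\mu ,
\]
which gives \eqref{en0} and \eqref{log}. To justify this, take first $\eta$ with compact support and multiply it by a cut-off $\zeta_R=\zeta(|v|/R)$. Both $A\zeta_R$ and $\na_v\zeta_R$ are $O(1/R)$. The computation and the Cauchy-Schwarz inequality bound $\eta\zeta_R\na_vf$ in $L^2(dt\,d\mu)$ uniformly in $R$, so that one can let $R\to\infty$. The condition on the support is removed with cut-offs in $x$ whose gradients tend to zero uniformly. For \eqref{log}, note that $0\le w\le f$ and $|\na_vw|\le|\na_vf|$.
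\ef

Fix $\ell\le1/8$ so small that on balls of radius $8\ell$ the metric, in normal coordinates, is uniformly equivalent to the Euclidean one and has bounded derivatives. Let $(x_i)$ be a maximal $\ell$-separated set, $B_i=B(x_i,\ell)$ and $kB_i=B(x_i,k\ell)$. The $B_i$ cover $M$, the $8B_i$ have bounded overlap, and $\nu(B_i)\asymp\nu(x_i,1)\asymp e^{-V(x_i)}$. Take a smooth partition of unity $(\theta_i)$ with $\theta_i$ supported in $2B_i$ and $|\na\theta_i|\le C$, and set
\[
\bar f(x)=\sum_i\theta_i(x)\fint_{B_i}f\,d\mu .
\]
The map $f\mapsto\bar f$ preserves positivity and is bounded from $L^q(\mu)$ to $L^q(\nu)$. For any constant $c$,
\begin{equation}\label{bar}
\sup_{kB_i}\big(|\bar f-c|+|\na\bar f|\big)\le C\fint_{(k+3)B_i}|f-c|\,d\mu,\qquad k=1,4 .
\end{equation}

The case $q=2$ of the next lemma is the kinetic Poincar\'e inequality of \cite{aamn}. Proofs through the divergence equation appear in \cite{clw,dhhm}. We also need sources which are only integrable.

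\begin{lemma}\label{poinc}
Let $I$ be an interval of length one and $q\in\{1,2\}$. Denote by $|\cdot|_q$ the $L^q$ norm on $I\times\{x\in4B_i\}$ for the measure $dt\,d\mu$, normalized to have mass one. If $f$ solves \eqref{eq} there, $|f|_2<\infty$ and $c$ is the mean of $f$, then
\[
|f-c|_q\le C\big(|\na_vf|_2+|F|_q\big).
\]
\end{lemma}

\pf Since $|f-\Pi f|_2\le|\na_vf|_2$, it suffices to estimate $\Pi f-c$. Let $q'$ be the conjugate exponent and let $\kappa(t,x)\in L^{q'}$ have mean zero. Write $\dv_\nu Y=e^V\dv(e^{-V}Y)$. There exist a function $a(t,x)$ and a vector field $Y(t,x)$, vanishing on the boundary of $I\times4B_i$, such that
\[
\p_ta+\dv_\nu Y=\kappa,\qquad |(a,Y)|_{q'}+|\na_{t,x}(a,Y)|_2\le C|\kappa|_{q'} .
\]
Indeed, by Bogovskii's theorem \cite{bog}, the divergence has a bounded right inverse from the mean-zero functions of $L^s$ to $W_0^{1,s}$, $1<s<\infty$, on a bounded convex domain of $\bR^{n+1}$. In normal coordinates the normalized measure has a density $\omega(x)$ such that $\omega$ and $1/\omega$ are uniformly bounded and Lipschitz. We solve $\dv_{t,x}(\omega a,\omega Y)=\omega\kappa$ with $s=2$ if $q=2$, and with $s=n+2$ if $q=1$, in which case $W^{1,s}\subset L^\infty$.

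Choose a radial function $b\in C_0^\infty(\bR^n)$ with $\Pi(b\,v\otimes v)=\mathrm{Id}$, and put $\phi=a+b(v)\,Y\cdot v$. Since $\Pi A\phi=\dv_\nu\Pi(v\phi)$, one has $\Pi(\p_t+A)\phi=\kappa$. Testing \eqref{eq} against $\phi$ gives
\[
\fint(\Pi f)\,\kappa=-\fint(f-\Pi f)(\p_t+A)\phi+\fint\na_vf\cdot\na_v\phi-\fint F\phi .
\]
By \eqref{ass}, the norms $|(\p_t+A)\phi|_2$, $|\na_v\phi|_2$ and $|\phi|_{q'}$ are at most $C|\kappa|_{q'}$. The lemma follows by duality.
\ef

Let $u(t)=S_tu_0$ with $u_0\in L^2(\mu)$, and let $\eta>0$ be bounded, with $|\na\eta|\le\eta$. Then $\eta$ varies by a bounded factor on each $4B_i$. Summing Lemma \ref{poinc} and \eqref{bar} over $i$, we obtain for every interval $I$ of length one
\begin{equation}\label{hypo}
\int_I\big(\|\eta(u-\bar u)\|^2+\|\eta\na\bar u\|^2\big)dt\le C\int_I\|\eta\na_vu\|^2dt .
\end{equation}

\begin{lemma}\label{short}
(a). Let $a(t)=\frac23e^{-t/3}$ and let $\rho$ be smooth on $M$, with $|\na\rho|\le K$. Then
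\[
S_t\big(e^{|v|^2/3+\rho}\big)\le e^{C_T(1+K^2)}e^{a(t)|v|^2/2+\rho},\qquad 0\le t\le T .
\]
(b). For $z=(x,v)\in TM$ and $\alpha\ge0$,
\[
\|e^{\alpha d(x,\cdot)}p_4(\cdot,z)\|^2\le Ce^{C\alpha^2}\frac{e^{|v|^2/4}}{\nu(x,1)} .
\]
\end{lemma}

\pf (a). For $f=e^{a|v|^2/2+\rho}$ one has
\[
\frac{(\p_t+A+N)f}{f}=\Big(\frac{a'}2+a(1-a)\Big)|v|^2+v\cdot(\na\rho-a\na V)-an .
\]
The coefficient of $|v|^2$ is at least $a/6$, so the right-hand side is at least $-C_T(1+K^2)$. The claim follows from It\^o's formula and Fatou's lemma.

(b). We use the local boundedness theorem of \cite{pp,gimv}. If $f\ge0$ solves
\[
\p_tf+\xi\cdot\na_yf=\dv_\xi(\mathsf a\na_\xi f)+\mathsf b\cdot\na_\xi f
\]
in $Q=\{-1<t\le0,\ |y|<1,\ |\xi|<1\}$, with $\mathsf a$ uniformly elliptic and $\mathsf a,\mathsf b$ bounded, then $f(0,0,0)\le C\|f\|_{L^2(Q)}$, where $C$ depends only on $n$ and on these bounds.

In normal coordinates $(y,\xi)$ centered at $x$, the equation \eqref{eq} with $F=0$ has this form, with $|\mathsf b|\le C(1+|\xi|^2)$. Take $r=c/(1+|v|^2)$, $c$ small. A Galilean transformation and a dilation map
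\[
\{-r^2<t-1\le0,\ |y-(t-1)v|<r^3,\ |\xi-v|<r\}
\]
onto $Q$ and replace $\mathsf b$ by $r\mathsf b$, which is bounded. On this set the density of $\mu$ is comparable to $e^{-V(x)-|v|^2/2}$. Hence for $0\le g\in L^2(\mu)$,
\begin{align*}
S_1g(z)^2&\le Cr^{-4n}e^{V(x)+|v|^2/2}\sup_{t\le1}\int_{B(x,1)}(S_tg)^2d\mu\\
&\le Ce^{C\alpha^2}e^{V(x)+2|v|^2/3}\|e^{-\alpha d(x,\cdot)}g\|^2 ,
\end{align*}
where we used \eqref{en} with $\eta=e^{-\alpha d(x,\cdot)}$. Applying this at another point $z'$, we get
\[
S_1g(z')\le Ce^{C\alpha^2}e^{V(x)/2}\|e^{-\alpha d(x,\cdot)}g\|\;e^{|v'|^2/3+\rho(x')},\qquad
\rho=(\alpha+\|\na V\|_\infty)\,\overline{d(x,\cdot)} .
\]
Now apply $S_3$ and evaluate at $z$. Since $a(3)<1/4$, part (a) gives
\[
S_4g(z)\le Ce^{C\alpha^2}e^{V(x)/2+|v|^2/8}\|e^{-\alpha d(x,\cdot)}g\| .
\]
By duality and \eqref{J}, this is (b).
\ef

\section{Decay rates for general potentials}

Estimates pass from $S_t$ to $L$ through the following inequality. For $e^{-tL}$ it is a consequence of the spectral theorem and Jensen's inequality. It holds for $S_t$ with the same constant.

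\begin{lemma}\label{jensen}
Let $g\ge0$ be a non-zero Lipschitz function on $M$ with compact support. Then
\[
\w{g,S_tg}\ge\|g\|^2\exp\big(-t\|\na g\|^2/\|g\|^2\big),\qquad t\ge0 .
\]
\end{lemma}

\pf Apply \eqref{log} with $\eta=g$ and $f=S_tg/\ep$. Its right-hand side is at least $-\|\na g\|^2$. By Jensen's inequality,
\[
-t\frac{\|\na g\|^2}{\|g\|^2}\le\int\frac{g^2}{\|g\|^2}\log\frac{\ep+S_tg}{\ep+g}\,d\mu\le\log\frac{\w{g,\ep+S_tg}}{\|g\|^2}.
\]
Let $\ep\to0$.
\ef

\noindent{\bf Proof of Theorem \ref{th2}.} (a). If either quantity has the stated decay, then Lemma \ref{jensen} or its analogue for $L$ gives $C_1,c,t_1$ such that
\begin{equation}\label{n0}
\|g\|^2\exp\big(-t\|\na g\|^2/\|g\|^2\big)\le C_1e^{-\Lambda(ct)}\|g\|^2_{L^1(\nu)},\qquad t\ge t_1 .
\end{equation}
The choice $g=(1-d(x,\cdot))_+$, $t=t_1$ shows that $\inf_x\nu(x,1)>0$. Next we argue as in \cite{cou}. Let $s\ge ct_1$. If $\|g\|^2\ge C_1e^{-\Lambda(s)}\|g\|_{L^1(\nu)}^2$, then \eqref{n0} with $t=2s/c$ gives
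\[
\frac{2s}{c}\frac{\|\na g\|^2}{\|g\|^2}\ge\Lambda(2s)-\Lambda(s)\ge s\Lambda'(2s).
\]
In all cases, therefore,
\begin{equation}\label{nash}
\|g\|^2\le\frac C{\Lambda'(s)}\|\na g\|^2+C_1e^{-\Lambda(s)}\|g\|^2_{L^1(\nu)},\qquad s\ge ct_1 .
\end{equation}
By density this holds for $0\le g\in H^1(\nu)\cap L^1(\nu)$.

Let $u(t)=p_t(\cdot,z)$ and $y_k=\|u(k)\|^2$ for integers $k\ge4$. By \eqref{en0}, $\|u(t)\|$ is non-increasing and $2\int_k^{k+1}\|\na_vu\|^2dt=y_k-y_{k+1}$. Apply \eqref{nash} to $\bar u(t)$, whose $L^1$ norm is bounded, and use \eqref{hypo} with $\eta=1$. We obtain
\[
y_{k+1}\le2\int_k^{k+1}\big(\|u-\bar u\|^2+\|\bar u\|^2\big)dt\le\frac{y_k-y_{k+1}}{c_2\Lambda'(s)}+C_2e^{-\Lambda(s)},
\]
where $c_2>0$ and $c_2\Lambda'(0)\le1$. Take $s=s_k=ct_1+c_2k/4$ and put $\alpha=c_2\Lambda'(s_k)\le1$. If $y_k\le Ye^{-\Lambda(s_k)}$ with $Y\ge2C_2$, then by concavity of $\Lambda$
\[
y_{k+1}\le\frac{1+\alpha/2}{1+\alpha}Ye^{-\Lambda(s_k)}\le\Big(1-\frac\alpha4\Big)Ye^{-\Lambda(s_k)}\le Ye^{-\Lambda(s_{k+1})} .
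\]
Lemma \ref{short} starts the induction at $k=4$ with $Y=Ce^{|v|^2/4}$. The bound for $p_t$ follows from $p_t(z,z')\le\|p_{t/2}(z,\cdot)\|\,\|p_{t/2}(\cdot,z')\|$. The bound for $h_t$ follows from the same induction, with \eqref{nash} applied directly to $h_t(\cdot,x)$ and the local estimate $\|h_4(\cdot,x)\|^2\le C/\nu(x,1)$.

(b). Let $f=(\la+A+N)^{-1}g$ and $f_0=(\la+L)^{-1}g$. The function $f$ is smooth, and by \eqref{en0}
\[
Q:=\w{g,f}=\la\|f\|^2+\|\na_vf\|^2,\qquad Q_0:=\w{g,f_0}=\la\|f_0\|^2+\|\na f_0\|^2 .
\]
Testing the equation of $f$ against $f_0$ gives $Q_0=\la\w{f,f_0}-\w{\na_vf,\na f_0}\le(QQ_0)^{1/2}$. Hence $Q_0\le Q$. On the other hand, $f$ is a stationary solution of \eqref{eq} with $F=g-\la f$, and $\|F\|\le2\|g\|$. By Lemma \ref{poinc} and \eqref{bar},
\[
\|f-\bar f\|^2+\|\na\bar f\|^2+\la\|\bar f\|^2\le C(Q+\|g\|^2).
\]
Thus $Q=\w{(\la+L)f_0,\bar f}+\w{g,f-\bar f}\le C(Q_0^{1/2}+\|g\|)(Q+\|g\|^2)^{1/2}$, which is the upper bound. The last assertion follows by letting $\la\to0$.
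\ef

\section{Global-in-time estimates for the fundamental solution}

We shall show that (a) and (b) of Theorem \ref{th1} are both equivalent to the existence of a constant $C$ with the following three properties.

\smallskip
\noindent{\bf (H1)} $\nu(x,2r)\le C\nu(x,r)$ for all $x\in M$, $r>0$.

\smallskip
\noindent{\bf (H2)} For every ball $B=B(x,r)$ and $g\in H^1(\nu)$,
\[
\int_B|g-g_B|^2d\nu\le C\Psi(r)\int_Me^{-d(x,\cdot)/(Cr)}|\na g|^2d\nu .
\]
\noindent{\bf (H3)} For every $r\ge1$ and every $1$-Lipschitz function $\delta$ on $M$, there is a Lipschitz function $\psi$ with $|\psi-\delta/r|\le C$, $|\na\psi|\le C$ and
\[
\|g\na\psi\|^2\le C\big(\|\na g\|^2+\Psi(r)^{-1}\|g\|^2\big),\qquad g\in H^1(\nu).
\]

Condition (H3) is a global variant of the cut-off Sobolev inequality of \cite{bb}. If $\Psi(r)=r^2$, it always holds, with $\psi=\delta/r$. We use freely the usual consequence of (H1),
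\[
\nu(x,R)\le C\Big(\frac{R+d(x,x')}r\Big)^C\nu(x',r),\qquad r\le R .
\]
We also need some properties of $\Phi$. For each $\theta\ge1$ there is $K\ge1$ such that
\begin{equation}\label{Phi}
\Phi(\theta d,t/\theta)\le K\Phi(d,t),\qquad \theta\,\Phi(d,Kt)\le\Phi(d,t).
\end{equation}
These follow from the left and the right inequality in \eqref{Psi}, respectively, after multiplying $r$ by a constant in the definition of $\Phi$. Moreover $\Phi(d,t)\ge d/r_t-1$, $\Phi(d,t)\ge cd^2/t$ and $\Phi(2r_t,t)\le C$.

\subsection{The upper bound}
Assume (H1)--(H3). Fix $z_0=(x_0,v_0)$. For a small $\la>0$, which is chosen in the next lemma, put
\[
E_r(u)=\|e^{\la d(x_0,\cdot)/r}u\|^2 .
\]

\begin{lemma}\label{davies}
If $\la$ is small enough, then $E_r(S_tu_0)\le Ce^{Ct/\Psi(r)}E_r(u_0)$ for all $r,t>0$ and $u_0\in L^2(\mu)$.
\end{lemma}

\pf It suffices to prove this with $d(x_0,\cdot)$ replaced by $\delta=\min(d(x_0,\cdot),R)$, uniformly in $R$. For $r\le1$, use \eqref{en} with $\eta=e^{\la\delta/r}$. For $r\ge1$, take $\psi$ from (H3), $\eta=e^{\la\psi}$ and $u=S_tu_0$. By (H3) with $g=\eta\bar u$,
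\[
\|\eta\bar u\na\psi\|^2\le C\big(\|\eta\na\bar u\|^2+\la^2\|\eta\bar u\na\psi\|^2+\Psi(r)^{-1}\|\eta u\|^2\big),
\]
and the middle term is absorbed if $\la$ is small. Since $\na\psi$ is bounded, \eqref{hypo} gives, for $I=[t,t+1]$,
\[
\int_I\|u\na\eta\|^2ds=\la^2\int_I\|\eta u\na\psi\|^2ds\le C\la^2\int_I\big(\|\eta\na_vu\|^2+\Psi(r)^{-1}\|\eta u\|^2\big)ds .
\]
Let $y=\|\eta u\|^2$ and $4C\la^2\le1$. Then \eqref{en} yields $y(t+1)\le y(t)+\Psi(r)^{-1}\int_Iy\,ds$. It also yields $y(s)\le Cy(t)$ on $I$, because $|\na\eta|\le\eta$. Hence $y(t+1)\le(1+C/\Psi(r))y(t)$, and the lemma follows by iteration.
\ef

\begin{prop}\label{upper}
Let $u(t)=p_t(\cdot,z_0)$. For $t\ge4$ and $0<r\le r_t$,
\begin{equation}\label{Er}
E_r(u(t))\le\frac{Ce^{|v_0|^2/4}}{\nu(x_0,r_t)}\,e^{Ct/\Psi(r)} .
\end{equation}
Moreover, the inequality in \eqref{U} holds for $t\ge8$.
\end{prop}

\pf Define $t_0=4$ and $t_{j+1}=t_j+\lceil\Psi(2^j)\rceil$. By \eqref{Psi}, $t_j\le C\Psi(2^j)$. The main point is the boundedness of
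\[
a_j=\nu(x_0,2^j)\,E_{2^j}(u(t_j)).
\]
Fix $j$, and write $r=2^j$ and $W=\nu(x_0,r)$. By Lemma \ref{davies},
\begin{equation}\label{step}
WE_r(u(t))\le Ca_j,\qquad t_j\le t\le t_{j+1}.
\end{equation}
Let $0<\ep<1<K$. Cover $B(x_0,Kr)$ by balls $B(y_k,\ep r)$ whose centers are $\ep r$-separated and lie in $B(x_0,Kr)$. By (H1), each of them has measure at least $W/C_{\ep,K}$, and the sum over $k$ of the corresponding weights in (H2) is bounded independently of $\ep$ and $K$. Since $\int\bar u\,d\nu\le C$ and $\Psi(\ep r)\le C\ep^2\Psi(r)$, (H2) gives
\[
\int_{B(x_0,Kr)}\bar u^2d\nu\le C\ep^2\Psi(r)\|\na\bar u\|^2+C_{\ep,K}W^{-1}.
\]
Outside this ball we use \eqref{step}. Thus for $t_j\le t\le t_{j+1}$,
\[
\|u\|^2\le2\|u-\bar u\|^2+C\ep^2\Psi(r)\|\na\bar u\|^2+\big(C_{\ep,K}+Ce^{-2\la K}a_j\big)W^{-1}.
\]
Average this over $[t_j,t_{j+1}]$. The left-hand side is non-increasing in $t$. On the right we use \eqref{hypo} and $\int_{t_j}^\infty\|\na_vu\|^2dt\le\|u(t_j)\|^2\le a_j/W$. The result is
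\[
W\|u(t_{j+1})\|^2\le C\kappa_j\,a_j+C_{\ep,K},\qquad \kappa_j=\Psi(2^j)^{-1}+\ep^2+e^{-2\la K}.
\]
By the Cauchy-Schwarz inequality, $E_{2r}(u)\le E_r(u)^{1/2}\|u\|$. Together with \eqref{step} and (H1), this gives
\[
a_{j+1}\le C_0\,a_j^{1/2}\big(\kappa_ja_j+C_{\ep,K}\big)^{1/2},
\]
where $C_0$ does not depend on $\ep,K,j$. Choose $\ep$, $K$ and $j_0$ such that $C_0^2\kappa_j\le1/16$ for $j\ge j_0$. Then $a_{j+1}\le\frac12a_j+C$ for $j\ge j_0$, while $a_{j+1}\le Ca_j$ for all $j$ by \eqref{step}. Lemma \ref{short} bounds $a_0$, and we conclude that
\[
a_j\le Ce^{|v_0|^2/4},\qquad j\ge0 .
\]

Now let $t\ge4$ and $1\le r\le r_t$. Take the largest $j$ with $2^j\le r$ and $t_j\le t$. Then $2^j\ge cr$, and Lemma \ref{davies} gives
\[
E_r(u(t))\le E_{2^j}(u(t))\le Ce^{Ct/\Psi(r)}a_j/\nu(x_0,2^j).
\]
This implies \eqref{Er}, since $\nu(x_0,r_t)/\nu(x_0,2^j)\le C(t/\Psi(r))^C$. For $r<1$, \eqref{Er} follows in the same way from Lemma \ref{davies} and Lemma \ref{short} with $\alpha=\la/r$.

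Finally let $t\ge8$ and $d=d(x,x')$. The semigroup law, the triangle inequality, \eqref{J} and \eqref{Er} give
\begin{equation}\label{sym}
p_t(z,z')\le\frac{Ce^{(|v|^2+|v'|^2)/8}}{(\nu(x,r_t)\nu(x',r_t))^{1/2}}\exp\Big(-\frac{\la d}r+\frac{Ct}{\Psi(r)}\Big)
\end{equation}
for $r\le r_{t/2}$. The case $r=r_{t/2}$ implies the same bound for all larger $r$. By \eqref{Phi}, the infimum in $r$ of the exponential is at most $e^{-c\Phi(d,t)}$. A part of this factor absorbs $\nu(x,r_t)/\nu(x',r_t)\le C(1+d/r_t)^C$.
\ef

\subsection{The lower bound}
We still assume (H1)--(H3). We first show that the fundamental solution has the expected size on most of a space-time cylinder.

\begin{lemma}\label{most}
There are $K\ge2$ and $C$ with the following property. Let $T\ge C$, $t\ge T^2$, $|v_0|\le1$, $B=B(x_0,Kr_t)$ and $W=\nu(x_0,r_t)$. Then the set
\[
\big\{(s,z):\ t/4\le s\le3t/4,\ x\in B,\ p_s(z,z_0)<e^{-T}/W\big\}
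\]
has $ds\,d\mu$-measure at most $CT^{-1/4}\,tW$.
\end{lemma}

\pf Write $r=r_t$ and $u(s)=p_s(\cdot,z_0)$ for $s\in[t/4,3t/4]$. By Proposition \ref{upper} and \eqref{J},
\begin{equation}\label{ptw}
Wu(s,z)\le Ce^{|v|^2/8}e^{-c\,d(x_0,x)/r}.
\end{equation}
Hence $\|u(s)\|^2\le C/W$, and we can fix $K$ so that $\int_Bu(s)d\mu\ge3/4$. For $c_1>0$ small, the set $\Omega_s=\{x\in B,\ Wu(s)\ge c_1\}$ carries at least half of the mass of $u(s)$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{PZ}
\mu(\Omega_s)\ge c\,\nu(B).
\end{equation}
Put $w=\log(1+e^TWu)$. Then $0\le w\le T+C+|v|^2/8$ by \eqref{ptw}, and $w\ge T-C$ on $\Omega_s$. The right-hand side of \eqref{log} is at least $\frac12\|\eta\na_vw\|^2-2\|\na\eta\|^2$. Therefore, for every subinterval $I$ of $[t/4,3t/4]$,
\begin{equation}\label{logI}
\int_I\|\eta\na_vw\|^2ds\le CT\|\eta\|^2+4|I|\,\|\na\eta\|^2 .
\end{equation}

\emph{Step 1. Two uses of \eqref{logI}.} Divide $[t/4,3t/4]$ into equal windows $I$ of length between $T$ and $2T$, and denote by $\mathrm{Av}_I$ the average over the windows. Set
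\[
e_{i,I}=\fint_I\fint_{4B_i}|\na_vw|^2d\mu\,ds .
\]
Take for $\eta$ a cut-off equal to $1$ on $4B_i$ and supported in $5B_i$. Since $|I|\ge T$, we get
\begin{equation}\label{cell}
e_{i,I}\le C,
\end{equation}
with $C$ independent of $T$. This is the reason for the length of the windows.

Next take $\eta=e^{-\la_1\psi}$, where $\psi$ is given by (H3) for $\delta=d(x_0,\cdot)$ and $\la_1>0$ is a small constant. Then $C\eta^2$ dominates the weight of (H2) for the ball $B$. By (H1), $\eta\in H^1(\nu)$ and $\|\eta\|^2\le CW$. By (H3) with $g=\eta$, one has $\|\na\eta\|^2\le C\la_1^2(\|\na\eta\|^2+t^{-1}\|\eta\|^2)$, so that $\|\na\eta\|^2\le CW/t$. Thus \eqref{logI}, on the whole interval, gives
\begin{equation}\label{total}
\mathrm{Av}_I\sum_i\nu(B_i)\,\eta(x_i)^2e_{i,I}\le\frac{CWT}t .
\end{equation}

\emph{Step 2. Oscillation in a cell.} Let $w_I=\fint_I\bar w\,ds$, a function on $M$. We claim that
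\begin{equation}\label{osc}
\sup_{B_i}|\na w_I|\le Ce_{i,I}^{1/2},\qquad \fint_I\fint_{B_i}|w-w_I|\,d\mu\,ds\le CTe_{i,I}^{1/2}.
\end{equation}
Cover $I$, with bounded multiplicity, by unit intervals $I_k\subset I$ such that $|I_k\cap I_{k+1}|\ge1/2$. Let $m_k$, $\sigma_k$ and $\epsilon_k$ be the means of $w$, $|w-m_k|$ and $|\na_vw|^2$ over $I_k\times\{x\in4B_i\}$. Lemma \ref{poinc} with $q=1$ and $F=|\na_vw|^2$ gives $\sigma_k\le C(\epsilon_k^{1/2}+\epsilon_k)$. Hence, by \eqref{cell},
\[
\sum_k\sigma_k\le CT\big(e_{i,I}^{1/2}+e_{i,I}\big)\le CTe_{i,I}^{1/2}.
\]
By \eqref{bar}, $|\na w_I|\le CT^{-1}\sum_k\sigma_k$ on $B_i$. This is the first bound in \eqref{osc}. Since $|m_k-m_{k+1}|\le2(\sigma_k+\sigma_{k+1})$, the mean of $|w-m_1|$ over $I\times\{x\in4B_i\}$ is at most $C\sum_k\sigma_k$. By \eqref{bar}, so is $\sup_{B_i}|w_I-m_1|$. This gives the second bound.

\emph{Step 3. Oscillation in $B$.} Let $c_I$ be the mean of $w_I$ on $B$. From (H2), \eqref{osc} and \eqref{total}, one obtains
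\[
\mathrm{Av}_I\fint_B|w_I-c_I|^2d\nu\le CT,\qquad
\mathrm{Av}_I\fint_I\fint_B|w-w_I|\,d\mu\,ds\le CT\Big(\frac Tt\Big)^{1/2}.
\]
As $t\ge T^2$, the numbers $D_I=\fint_I\fint_B|w-c_I|\,d\mu\,ds$ satisfy $\mathrm{Av}_ID_I\le CT^{1/2}$. So $D_I\le T^{3/4}$, except for a proportion at most $CT^{-1/4}$ of the windows. If $D_I\le T^{3/4}$, then \eqref{PZ} forces $c_I\ge T-C-CT^{3/4}\ge1+T/2$. In such a window the set $\{w\le1\}$ has relative measure at most $2T^{-1/4}$ in $I\times\{x\in B\}$. Since $Wu<e^{-T}$ implies $w\le1$, the lemma is proved.
\ef

\begin{prop}\label{lower}
Conditions (H1)--(H3) imply \eqref{Lo}.
\end{prop}

\pf Let $|v|,|v'|\le1$, and assume first that $d(x,x')\le r_t$. One has
\[
p_t(z,z')\ge\fint_{t/4}^{3t/4}\int_{B(x,r_t)}p_{t-s}(z,y)\,p_s(y,z')\,d\mu(y)\,ds .
\]
Apply Lemma \ref{most} with $z_0=z'$ and with $z_0=Jz$, and fix $T$ large. For $t\ge t_*:=T^2$, the two factors are at least $e^{-T}/\nu(x,r_t)$ and $e^{-T}/\nu(x',r_t)$ simultaneously on half of the domain of integration. Hence
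\begin{equation}\label{near}
p_t(z,z')\ge\frac c{\nu(x,r_t)},\qquad t\ge t_*,\quad d(x,x')\le r_t,\quad |v|,|v'|\le1 .
\end{equation}

The rest is the usual chain argument. Let $d=d(x,x')$ and $t\ge6t_*(1+d)$. Let $m$ be the least positive integer with $3d/m\le r_{t/m}$. The integer $\lfloor t/t_*\rfloor$ has this property, so $t/m\ge t_*$. Divide a minimizing geodesic from $x$ to $x'$ into $m$ equal parts. In the semigroup law with $m$ equal time steps, restrict each intermediate variable to $|v|\le1$ and to the ball of radius $r_{t/m}/3$ around the corresponding division point. Then \eqref{near} and (H1) give $p_t(z,z')\ge c^m/\nu(x,r_t)$. If $m\ge2$, the number $r=r_{t/(m-1)}$ satisfies $t/\Psi(r)=m-1<3d/r$. Therefore $m-1\le\Phi(6d,t)\le C\Phi(d,t)$, and \eqref{Lo} follows.
\ef

\subsection{Necessity of the conditions}

\begin{prop}\label{converse}
The estimates \eqref{U} and \eqref{Lo} imply (H1)--(H3).
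\end{prop}

\pf For bounded $r$, the three conditions follow from the standing assumptions, with $\psi=\delta/r$. Let $r$ be large and $t=\Psi(r)$. Since $t\ge r^2/C$, \eqref{Lo} gives
\begin{equation}\label{nd}
p_t(z,z')\ge c/\nu(x,r),\qquad d(x,x')\le2r,\quad|v|,|v'|\le1 .
\end{equation}
Integrating in $z'$, we obtain (H1).

\emph{Proof of} (H2). We may take $g\in C_0^\infty(M)$. We use a decomposition into forward and backward martingales, in the manner of Lyons and Zheng \cite{lz}. Let $Z_s=(X_s,v_s)$, $0\le s\le t$, be the diffusion with generator $-A-N$ and initial measure $\mu$. The reversed process has generator $A-N$. The function $\phi=v\cdot\na g$ satisfies $N\phi=\phi$ and $\na_v\phi=\na g$. Write It\^o's formula for $\phi$ along both processes and add the two identities. The boundary terms and the terms containing $A\phi$ cancel, and there remains
\[
g(X_0)-g(X_t)=\int_0^t\phi(Z_s)\,ds=\frac12(\mathcal M_t+\mathcal M_t^*).
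\]
Here $\mathcal M$ and $\mathcal M^*$ are martingales for the direct and the reversed process, both with bracket $2\int_0^t|\na g(X_s)|^2ds$ at time $t$. Let $B=B(x_0,r)$ and $\Omega=\{x\in B,\ |v|\le1\}$. Square the identity and integrate it over the event $\{Z_0\in\Omega,\ Z_t\in\Omega\}$. Keep only the condition on $Z_0$ for $\mathcal M$, and only the one on $Z_t$ for $\mathcal M^*$. With \eqref{nd} and \eqref{J}, this gives
\begin{align*}
c\int_B|g-g_B|^2d\nu&\le\iint_{\Omega\times\Omega}|g(x)-g(x')|^2p_t(z,z')\,d\mu\,d\mu\\
&\le2\int_0^t\int_M\Pi(S_s1_\Omega)\,|\na g|^2d\nu\,ds .
\end{align*}
It remains to see that $\Pi(S_s1_\Omega)\le Ce^{-c\dist(\cdot,B)/r}$ for $s\le t$. For $s\ge C$, this follows from \eqref{U} and (H1). For $s\le C$, it follows from Lemma \ref{short}(a) with $\rho=-\overline{\dist(\cdot,B)}$.

\emph{Proof of} (H3). As $\delta$ may be unbounded, we regularize the phase $\chi=e^{i\ep\delta/r}$ instead, where $\ep>0$ is a small constant. Put
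\[
f=\frac1t\int_t^{2t}S_s\chi\,ds .
\]
Then $f$ is smooth, $|f|\le1$ and $|(A+N)f|\le2/t$. By \eqref{U} and (H1), one has $\int d(x,x')p_s(z,z')d\mu(z')\le Ce^{|v|^2/8}r$ for $t\le s\le2t$. Hence $|f-\chi|\le C\ep e^{|v|^2/8}$. We can therefore fix $\ep$ so that the local average $\bar f$ satisfies $|\bar f-\chi|\le1/2$. Define
\[
\psi=\frac\delta r+\frac1\ep\operatorname{Arg}(\bar f/\chi).
\]
Then $|\psi-\delta/r|\le C$. Since $\ep\psi$ is a continuous argument of $\bar f$, one has $|\na\psi|\le C|\na\bar f|$. Let $\sigma$ be the measure $\Pi(|\na_vf|^2)\,\nu$ on $M$. We apply \eqref{en}, Lemma \ref{poinc} and \eqref{bar} to the real and imaginary parts of $f$. For $g$ Lipschitz with compact support, they give
\begin{equation}\label{sigma}
\int g^2d\sigma\le C\big(\|\na g\|^2+t^{-1}\|g\|^2\big),\qquad
\sup_{B_i}|\na\bar f|^2\le C\frac{\sigma(4B_i)}{\nu(B_i)}+\frac C{t^2}.
\end{equation}
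Taking for $g$ a cut-off, we get $\sigma(4B_i)\le C\nu(B_i)$, so that $|\na\psi|\le C$. For general $g$, compare $g$ on $B_i$ and $\bar g$ on $4B_i$ with the mean of $g$ on $7B_i$. By \eqref{bar} and the Poincar\'e inequality of $7B_i$,
\[
\frac{\sigma(4B_i)}{\nu(B_i)}\int_{B_i}g^2d\nu\le C\int_{4B_i}\bar g^2d\sigma+C\int_{7B_i}|\na g|^2d\nu .
\]
Sum over $i$ and apply the first inequality of \eqref{sigma} to $\bar g$. Since $\|\na\bar g\|\le C\|\na g\|$ and $\|\bar g\|\le C\|g\|$, we obtain (H3), first for such $g$ and then on $H^1(\nu)$ by density.
\ef

\subsection{Comparison with the Witten Laplacian}
\leavevmode\smallskip

\noindent{\bf Proof of Theorem \ref{th1}.} By Propositions \ref{upper}, \ref{lower} and \ref{converse}, (b) is equivalent to (H1)--(H3).

The equivalence of (a) and (H1)--(H3) is a variant of the theorems of \cite{bb,bbk,ghl}, and it is contained in the proofs above. Replace $TM$, $\mu$, $A+N$, $\na_v$ by $M$, $\nu$, $L$, $\na$, and delete the factors depending on $v$. The equation entered only through the lemmas of Section 2 and the martingale decomposition, and these remain true.
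\begin{itemize}
\item Lemma \ref{energy} holds with the opposite sign for the cross terms.
\item Lemma \ref{poinc} follows from $\fint f\kappa=\fint\na f\cdot(\na a-Y)-\fint Fa$.
\item Lemma \ref{short} is replaced by the two-sided Gaussian bounds for $h_t$ on bounded time intervals. These hold because $\nu$ satisfies the doubling and Poincar\'e inequalities uniformly on balls of bounded radius (\cite[Chapter 5]{sc2}).
\item The decomposition is the one of \cite{lz}, $g(X_t)-g(X_0)=\frac12(\mathcal M_t-\mathcal M^*_t)$, with the same brackets.
\end{itemize}
Thus (a) implies (H1)--(H3). Conversely these conditions give the upper bound in (a) and the analogue of \eqref{near} for large $t$. Both hold for bounded $t$ by the local Gaussian bounds. The chain argument then has no restriction on $t/m$, and gives the lower bound in (a) for all $t,x,x'$.

For $\Psi(r)=r^2$, the equivalence of (a) and (c) on a complete weighted manifold is the theorem of Grigor'yan and Saloff-Coste (\cite{gr1,sc1,sc2}).
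\ef

\noindent{\bf Proof of Corollary \ref{cor}.} The kernels of $e^{-tP}$ and $e^{-t\Delta_V}$ with respect to $dxdv$ and $dx$ are
\[
\mathcal K_t(z,z')=\gm(z)p_t(z,z')\gm(z'),\qquad k_t(x,x')=e^{-V(x)/2}h_t(x,x')e^{-V(x')/2}.
\]
So \eqref{1inf} follows from \eqref{sym} and \eqref{near}. If $K$ is large, Theorem \ref{th1} and \eqref{Phi} give
\[
\mathcal K_t(z,z')\le Ce^{-(|v|^2+|v'|^2)/8}k_{Kt}(x,x').
\]
H\"older's inequality in $v'$ then gives the upper bound in \eqref{pq}. In the same way, for $K$ and $t$ large,
\[
k_{t/K}(x,x')\le C\mathcal K_t(z,z')\qquad\text{if } d:=d(x,x')\le c_0t,\quad|v|,|v'|\le1,
\]
where $c_0>0$ does not depend on $K$. For $d>c_0t$ one has $k_{t/K}\le C\exp(Cd-cKd^2/t)\le C\exp((C-cc_0K)d)$. The Riemannian volume of balls grows at most exponentially. For $K$ large, Young's inequality therefore shows that this part of $k_{t/K}$ has norm $O(e^{-t})$ from $L^p$ to $L^q$. Thus
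\[
\|e^{-t\Delta_V/K}\|_{p\to q}\le C\|e^{-tP}\|_{p\to q}+Ce^{-t}.
\]
The last term can be dropped. Indeed, testing on the indicator function of $\{x\in B_i,\ |v|\le1\}$ and using \eqref{near} and (H1), one finds $\|e^{-tP}\|_{p\to q}\ge ct^{-C}$.
\ef

\section{Applications}

\subsection{Potentials of logarithmic size}
Condition (c) is unchanged when a bounded function is added to $V$. Let $M=\bR^n$, $n\ge2$, and let $V=a\log(1+|x|)+O(1)$ satisfy \eqref{ass}, with $a\in\bR$. Then (c) holds if and only if $a<n$ (\cite{gs}). So $p_t$ has two-sided Gaussian bounds exactly in this range. In that case $\nu(x,r)\asymp r^n(1+|x|+r)^{-a}$, and \eqref{1inf} gives
\[
\|e^{-tP}\|_{1\to\infty}\asymp t^{-(n-\max(a,0))/2},\qquad t\ge C .
\]
For bounded $V$ and any $n\ge1$, \eqref{pq} reduces to the rate $t^{-\frac n2(\frac1p-\frac1q)}$, which is the one obtained in \cite{wz} for short-range potentials in dimension three.

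\subsection{Anomalous diffusion under a bounded force}
Owhadi \cite{ow} showed that a potential oscillating at infinitely many scales can make $e^{-tL}$ subdiffusive. Here is a potential of this kind for which everything is explicit. For an integer $m\ge0$ with binary digits $b_0,b_1,\dots$, let $\tau(m)$ be the number of indices $i$ with $b_i\ne b_{i+1}$. Put $\tau(m)=\tau(-1-m)$ for $m<0$. Then $|\tau(m+1)-\tau(m)|\le1$. Given $a>0$, there is thus a smooth function $U$ on $\bR$, with bounded derivative, such that $U(x)=a\tau(\lfloor x\rfloor)+O(1)$.

When the lowest $k$ digits of $m$ vary, each of the $2^k$ patterns of the relations $b_i\ne b_{i+1}$, $i<k$, occurs once. Hence
\[
\int_{j2^k}^{(j+1)2^k}e^{\pm U}dx\asymp e^{\pm a\tau(j)}(1+e^{\pm a})^k,\qquad j\in\mathbb Z,\ k\ge0 .
\]
It follows that $\nu=e^{-U}dx$ and $\nu'=e^Udx$ are doubling, and that $\nu(I)\nu'(I)\asymp\Psi(|I|)$ for all intervals $I$, where
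\[
\Psi(r)=r^\beta\ \text{ for } r\ge1,\qquad\beta=\log_2(2+2\cosh a).
\]
The inequality $(\operatorname{osc}_Ig)^2\le\nu'(I)\int_Ig'^2d\nu$ gives (H2). For (H3), let $\psi$ agree with $\delta/r$ on $r\mathbb Z$, with $\psi'$ proportional to $e^U$ on each $I=[jr,(j+1)r]$. Then $|\psi'|\le e^U/\nu'(I)\le C$ and
\[
\int_Ig^2\psi'^2d\nu\le\frac{\sup_Ig^2}{\nu'(I)}\le2\int_Ig'^2d\nu+\frac2{\nu(I)\nu'(I)}\int_Ig^2d\nu .
\]
So (a) holds for $U$ on $\bR$. By taking products it holds for $V(x)=\sum_jU(x_j)$ on $\bR^n$. Theorem \ref{th1} now gives \eqref{U} and \eqref{Lo} with $\Psi(r)=r^\beta$. In particular the mean distance traveled at time $t\ge C$ by a particle starting with $|v|\le1$ is comparable to $t^{1/\beta}$. Every $\beta>2$ occurs.

\subsection{The hypoelliptic Laplacian}
Let $V=0$. Condition (c) holds if $M$ has non-negative Ricci curvature, or if it is a Galois covering of a compact manifold whose group $\Gamma$ has polynomial growth (\cite{ly,sc2}). In both cases $p_t$ satisfies two-sided Gaussian bounds. For coverings, Theorem \ref{th2} transfers to $p_t$ the decay $e^{-ct^{1/3}}$, known for $h_t$ when $\Gamma$ has exponential growth (\cite{vsc,cou}). With Brooks' theorem \cite{br}, it shows that the decay is exponential if and only if $\Gamma$ is non-amenable.

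The two-sided bounds are uniform in Bismut's parameter $b\in\,]0,1]$, the inverse of the friction, for any $V$ satisfying (a). Indeed, $bA+N$ is the operator $A+N$ of the manifold $M$ with distances multiplied by $1/b$. This dilation preserves the standing assumptions, and it preserves \eqref{Psi} and (a) if $\Psi$ is replaced by $b^{-2}\Psi(b\,\cdot)$, all with the same constants. The constant in (b) depends on nothing else. Hence the kernel of $\exp(-t(b^{-1}A+b^{-2}N))$ satisfies the inequality in \eqref{U} for $t\ge Cb^2$, and the one in \eqref{Lo} for $t\ge C(b^2+b\,d(x,x'))$ and $|v|,|v'|\le1$, with $C$ independent of $b$.

\begin{rmk}\label{harnack}
For $L$, condition (c) is also equivalent to the parabolic Harnack inequality on cylinders of radius $r$ and height $r^2$. This part of the elliptic theory does not carry over, even if only bounded velocities are compared. Let $M=\bR^n$, $V=0$, $|\xi|=2r$ and $u(t)=p_t(\cdot,(-\xi,\xi))$, extended by zero to $t\le0$. This is a non-negative solution on $\bR\times\{|x|<r\}$. The explicit kernel of \cite[Lemma 2.1]{wz} gives $u(t,0,0)\asymp t^{-n/2}$ for $t\ge\log r$ and $r$ large. Thus $u(\log r,0,0)/u(r^2,0,0)$ tends to infinity with $r$. The reason is that a fast particle can enter the ball and stop near its center before it has had time to spread.
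\end{rmk}

\begin{rmk}
The lower bound \eqref{Lo} is proved only for bounded velocities and for distances at most proportional to $t$. Our method gives no uniformity as the friction tends to zero, and it does not cover unbounded forces.
\end{rmk}

\end{document}
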